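\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The lattice point discrepancy of almost every lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^d$ be a convex body whose boundary is smooth and
positively curved. We prove that, for almost every lattice, the number of
lattice points in $r\Omega$ differs from its expected value by
\[
O\big(r^{\frac{d-1}{2}+\frac{1}{2d+2}+\eps}\big).
\]
This lowers the exponent $d/2$ of W. M. Schmidt, but it does not reach the
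conjectured $(d-1)/2$. We also count the points in thin shells, and deduce
that the gaps between the values of almost every positive definite quadratic
form in three or four variables tend to zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a convex body in $\R^d$, $A$ an invertible matrix and $x$ a
vector. The number of points of $A(\Z^d+x)$ in $r\Omega$, its expected value,
and the discrepancy between the two are
\begin{gather*}
\N(A,r)=\sum_{y\in\Z^d+x}\chi_{r\Omega}(Ay),\qquad
\V(A,r)=\frac{r^d|\Omega|}{|\det A|},\\
\D(A,r)=\N(A,r)-\V(A,r).
\end{gather*}
In all that follows the origin is interior to $\Omega$, the boundary of
$\Omega$ is smooth with positive Gaussian curvature, and $x$ is arbitrary but
fixed.

For a ball and the integer lattice the discrepancy can be as large as
$r^{d-2}$. A typical lattice does better. V. Jarn\'\i k \cite{Jarnik} obtained
$O(r^{d/2+\eps})$ for the ball and almost every diagonal $A$ when $d\ge4$, and
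W. M. Schmidt \cite{Schmidt} proved in 1960 the same bound for every $\Omega$
and almost every lattice. F. G\"otze \cite{Gotze1} conjectured that for the
ball and almost every lattice the correct exponent is $(d-1)/2$. Mean square
estimates of this order are known for several families of lattices. See
\cite{HIW}, \cite{Holmin} and \cite{Kelmer}. However, passing from a mean
square to a bound valid for all radii costs a factor $r^{1/2}$, and this leads
back to $d/2$.

To our knowledge, for $d\ge4$ it was open whether the exponent $d/2$ can be
lowered at all, even for the ball. For $d=3$ the best exponent that we know is
$231/158=1.462\ldots$, proved by J. Guo \cite{JGuo} for every lattice. Our
first result lowers the exponent in every dimension $d\geq3$.

\begin{theorem}\label{thm_ae}
Let $d\ge3$. For almost every $A\in GL_d(\R)$ and every $\eps>0$,
\[
\D(A,r)=O\big(r^{d^2/(2d+2)+\eps}\big)\qquad\text{as }r\to+\infty.
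\]
\end{theorem}

By homogeneity, the same holds for almost every $A$ of determinant one. In
terms of the volume $\V$, Schmidt's exponent, the above exponent and the
conjectured one are respectively
\[
\frac12,\qquad \frac12-\frac1{2(d+1)},\qquad \frac12-\frac1{2d}.
\]
Thus we do not prove G\"otze's conjecture: we miss it by a factor
$r^{1/(2d+2)}$. In dimensions $3$, $4$, $5$ the exponents of $r$ are $9/8$,
$8/5$, $25/12$. For comparison, C. Bellotti and B. Kerr \cite{BK} have
recently obtained $55/42$ for the ball and the lattice $\Z^3$. Theorem
\ref{thm_ae} follows from an estimate of high moments.

\begin{theorem}\label{thm_moments}
Let $d\ge3$, $p=2d+2$ and $\eps>0$, and let $\mathcal K\subset GL_d(\R)$ be
compact. Then there exists $C$ such that for every $R\ge2$,
\begin{align*}
\left\{\int_{\mathcal K}|\D(A,R)|^p\,dA\right\}^{1/p}
&\le CR^{(d-1)/2+\eps},\\
\left\{\int_{\mathcal K}\sup_{R\le r\le 2R}|\D(A,r)|^p\,dA\right\}^{1/p}
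&\le CR^{(d-1)/2+1/p+\eps}.
\end{align*}
\end{theorem}

When $d\geq4$, the first estimate fails for the ball if $p>2d+8+20/(d-3)$. See
Remark \ref{rem_sharp}. The same method gives an asymptotic formula in all
shells of volume at least $r^{d/4+\eps}$.

\begin{theorem}\label{thm_shell}
Let $d\ge3$. For almost every $A\in GL_d(\R)$ and every $\eps>0$,
\[
\lim_{r\to+\infty}\frac{\N(A,r+w)-\N(A,r)}{\V(A,r+w)-\V(A,r)}=1,
\]
uniformly for $r^{1-3d/4+\eps}\le w\le1$.
\end{theorem}

H. Davenport and D. J. Lewis \cite{DL} conjectured that the gaps between the
values at integer points of an irrational positive definite quadratic form in
$d\ge5$ variables tend to zero. This was proved by G\"otze \cite{Gotze2}. In
two variables the statement is false, and in three or four variables it is, as
far as we know, open. For almost every form, Schmidt's theorem bounds the gap
after a value $s$ by $O(s^{1-d/4+\eps})$, which again tends to zero only when
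$d\ge5$. The next corollary settles the problem for almost every form in the
two remaining dimensions.

\begin{corollary}\label{cor_gaps}
Let $d\ge3$. For almost every positive definite quadratic form $Q$ in $d$
variables, the elements $s_1<s_2<\dots$ of $Q(\Z^d)$ satisfy
\[
s_{j+1}-s_j=O\big(s_j^{1-3d/8+\eps}\big)\qquad\text{as }j\to+\infty,
\]
for every $\eps>0$. In particular, $s_{j+1}-s_j\to0$.
\end{corollary}

Our starting point is an idea of L. Colzani, B. Gariboldi and G. Gigante
\cite{CGG}. They showed that an average over the dilations, added to the
average over the translations, enlarges the range of $p$ for which the $L^p$
norm of the discrepancy has order $r^{(d-1)/2}$. Indeed, when an even power of
the Fourier series of the discrepancy is expanded, this average damps the
terms for which $\sum\pm g(n_j)$ is large, where $g$ is the support function
of $\Omega$. We replace the dilations by all linear maps. The quantity that
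has to be small becomes the matrix
\[
\sum\pm\nabla g(n_j)\otimes n_j,
\]
whose trace, by Euler's formula, is the quantity in \cite{CGG}. For nearby
directions this matrix condition is a quadratic Parsell--Vinogradov system. It
is strong enough to give $p=2d+2$ with no average over the translations, and
with such a large $p$ the supremum over the radii costs little.

In place of the explicit integrals in \cite{CGG} we use the decoupling
theorems of J. Bourgain and C. Demeter \cite{BD} and of S. Guo and R. Zhang
\cite{GZ}. The reduction of a cone to its base is taken from \cite{PS} and
\cite{BD}, and the local linearization of the phase from \cite{BHS}. The
weights used for Theorem \ref{thm_shell} are a form of the refined decoupling
in \cite{GIOW}. For a similar passage from mean values to almost everywhere
bounds for Weyl sums, see \cite{Wooley}.

\section{Preliminary lemmas}

We write $e(u)=\exp(2\pi iu)$. The number $\eps>0$ is small and $L$ is
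arbitrarily large. A constant $C$ in an exponent depends only on $d$. The
constants implied by $\lesssim$, $\asymp$ and $O$ may depend on $\Omega$,
$\eps$, $L$, on fixed auxiliary functions, and on the compact set of matrices
under consideration. By compactness it is enough to work with concentric
Euclidean balls of matrices
\[
U_\sigma=\{A:|A-A_0|\le\sigma c_0\},\qquad 1\le\sigma\le3,\qquad
U_3\subset GL_d(\R).
\]
The support function and the gauge of $\Omega$ are
\[
g(\xi)=\sup_{y\in\Omega}\xi\cdot y,\qquad
\rho(y)=\inf\{r>0:y\in r\Omega\}.
\]
Both are homogeneous of degree one. Away from the origin they are positive and
smooth, and their Hessians have rank $d-1$.

\begin{lemma}\label{lm_fourier}
There exist functions $a_j$ and $b_j$, smooth away from the origin and
homogeneous of degree $-(d+1)/2-j$, such that for $|\xi|\ge1$,
\[
\widehat\chi_\Omega(\xi)=\sum_{j=0}^{d-1}
\big(a_j(\xi)e(-g(\xi))+b_j(\xi)e(g(-\xi))\big)+O\big(|\xi|^{-(3d+1)/2}\big).
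\]
\end{lemma}

\begin{proof}
See \cite{Herz} or \cite[Section 2]{CGG}.
\end{proof}

In the next three lemmas $(p,\alpha,\beta)$ is one of the two triples
\[
\text{(I)}\quad(2d+2,\ d^2-d,\ 0),\qquad\qquad\text{(II)}\quad(6,\ 0,\ 2).
\]
For $v\in\R^{d-1}$, let $\gamma(v)\in\R^\ell$ be the vector with coordinates
$v_i$ and $v_iv_j$, $i\le j$.

\begin{lemma}\label{lm_dec}
Let $K$ be a power of two, and divide $[0,1)^{d-1}$ into cubes $q$ of side
$1/K$. Assume that the Fourier transform of $f_q\in L^p(\R^\ell)$ is supported
within distance $K^{-2}$ of $\gamma(q)$. Then, for all positive numbers $m_q$,
\[
\Big\|\sum_qf_q\Big\|_p^p\lesssim K^{\alpha+\eps}
\Big(\sum_qm_q\Big)^\beta\sum_qm_q^{-\beta}\|f_q\|_p^p.
\]
\end{lemma}

\begin{proof}
The decoupling theorem of \cite{GZ}, in degree two and $d-1$ variables, states
that $\|\sum f_q\|_p\lesssim K^{\Gamma+\eps}(\sum\|f_q\|_p^p)^{1/p}$ for
$p\ge2$, where
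\[
\Gamma=\max\left\{(d-1)\Big(\frac12-\frac1p\Big),\
\max_{1\le j\le d-1}\Big(j\Big(1-\frac1p\Big)-\frac{j(j+2)}p\Big)\right\}.
\]
For the formulation with Fourier supports, see also \cite{GOZZ}. If $p=2d+2$,
the first entry is $d(d-1)/p$ and the others are $j(2d-1-j)/p\le d(d-1)/p$.
This gives (I).

The coordinates $(v_i,v_i^2)$ describe a parabola. The $\ell^2L^6$ decoupling
for the parabola \cite{BD}, applied for $i=1,\dots,d-1$ in turn with the other
variables frozen, gives
$\|\sum f_q\|_6\lesssim K^\eps(\sum\|f_q\|_6^2)^{1/2}$. Then (II) follows from
H\"older's inequality
$(\sum u_q^2)^3\le(\sum m_q)^2\sum m_q^{-2}u_q^6$.
\end{proof}

We now transfer this lemma to functions of a matrix. Let $h$ be either $g$ or
$\rho$, let $\lambda$ be large, and set
\[
\theta_0=[0,2)^{d-1},\qquad
\Sigma=\{\xi=s(t,1):\ |s/\lambda-1|\le\lambda^{-\eps},\ t\in\theta_0\}.
\]
For a half open dyadic cube $\theta\subset\theta_0$, let $\Sigma_\theta$ be the
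part of $\Sigma$ where $t\in\theta$. Let $\nu$ be a complex measure on $\Sigma$
with total variation at most $\lambda^{d+1}$, let $\Xi$ be a finite subset of
$\Sigma$, and let $c\in\R$. Define
\begin{gather*}
T_\theta(A)=\int_{\Sigma_\theta}e(h(A\xi))\,d\nu(\xi),\\
m_\theta(A)=|\theta|+\sum_{\xi\in\Xi\cap\Sigma_\theta}
\frac1{1+\lambda^{-2\eps}(h(A\xi)-c)^2},\\
J(\theta,\sigma)=\int_{U_\sigma}|T_\theta(A)|^p\,m_\theta(A)^{-\beta}\,dA.
\end{gather*}
Both $T_\theta$ and $m_\theta$ are additive in $\theta$. In case (I) the weights
play no role. The estimates below are uniform in $\nu$, $\Xi$ and $c$.

\begin{lemma}\label{lm_step}
Let $K$ be the largest power of two with $K^3\le\lambda^\eps$. Let $\theta$
have side $\kappa$, with $K^3\lambda^{-1/2}\le\kappa\le K^{-3}$, and let
$\theta'$ run over its dyadic subcubes of side $\kappa/K$. Then for
$1\le\sigma\le2$,
\[
J(\theta,\sigma)\lesssim K^{\alpha+\eps}\sum_{\theta'}J(\theta',\sigma+1/K)
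+\lambda^{-L}.
\]
\end{lemma}

\begin{proof}
Put $M=K^3$. Write the points of $\theta$ as $t=t_0+\kappa v$ with
$v\in[0,1)^{d-1}$, and let $P$ be the $(d-1)\times d$ matrix $(I,-t_0)$, so
that $P\xi=s\kappa v$. For $A\in U_3$ and $y_0=A(t_0,1)$,
\[
\nabla h(A(t,1))=\eta+\kappa Hv+O(\kappa^2),
\]
where $\eta=\nabla h(y_0)$ and $H$ is the product of $\nabla^2h(y_0)$ with the
first $d-1$ columns of $A$. This Hessian has kernel $\R y_0$ and range
$y_0^\perp$, so the columns of $H$ span $y_0^\perp$. Since
$\eta\cdot y_0=h(y_0)>0$, the square matrix $(H,\eta)$ is invertible. By
compactness, its inverse is bounded together with its derivatives in $A$.

For $z=(z_i,z_{ij})\in\R^\ell$ with $|z|\le2M$, define a $d\times(d-1)$ matrix
$W$ by
\[
\eta^TW=(\lambda\kappa)^{-1}(z_i),\qquad H^TW=(\lambda\kappa^2)^{-1}(z_{ij}),
\]
where $z_{ij}=0$ for $i>j$, and set $\Psi_z(A)=A+WP$. The matrix $W$ is linear
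in $z$. Together with its first derivatives in $A$, it is
$O(M/(\lambda\kappa^2))$, hence $O(1/M)$. By construction,
\begin{equation}\label{eq_linear}
h(\Psi_z(A)\xi)=h(A\xi)+z\cdot\gamma(v)+E_1+E_2+E_3,
\end{equation}
where, with $y=A(t,1)$,
\begin{align*}
E_1&=s\big(h(y+\kappa Wv)-h(y)-\kappa\nabla h(y)\cdot Wv\big)
=O\big(M^2/(\lambda\kappa^2)\big),\\
E_2&=s\kappa\big(\nabla h(y)-\eta-\kappa Hv\big)\cdot Wv=O(\kappa M),\\
E_3&=(s/\lambda-1)\,z\cdot\gamma(v)=O(\lambda^{-\eps}M).
\end{align*}
These three terms are $O(1)$, and so are their derivatives of every order with
respect to $z/M$. In particular $h(\Psi_z(A)\xi)-h(A\xi)=O(\lambda^\eps)$ on
$\Sigma_\theta$, and therefore
\begin{equation}\label{eq_weights}
m_{\theta'}(\Psi_z(A))\asymp m_{\theta'}(A),\qquad
m_{\theta}(\Psi_z(A))\asymp m_{\theta}(A).
\end{equation}

Let $0\le\omega\le1$ be a smooth function on $\R^\ell$, equal to one on
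$\{|z|\le1\}$ and supported in $\{|z|<2\}$. By \eqref{eq_linear},
\[
\omega(z/M)\,T_{\theta'}(\Psi_z(A))=\int_{\Sigma_{\theta'}}
e(z\cdot\gamma(v))\,\omega_\xi(z/M)\,d\nu(\xi),
\]
where the functions $\omega_\xi$ are supported in $\{|z|<2\}$ and have uniformly
bounded derivatives of each order. Restrict the Fourier transform of
$\omega_\xi$ to the ball of radius $K$. By the Hausdorff--Young inequality,
this changes the above function of $z$ by $O(\lambda^{-L})$ in $L^p(\R^\ell)$.
The new function has Fourier transform supported within distance $K/M=K^{-2}$
of $\gamma(q)$, where $q=(\theta'-t_0)/\kappa$. We apply Lemma \ref{lm_dec}
with $m_q=m_{\theta'}(A)\ge\lambda^{-d}$. By \eqref{eq_weights},
\begin{multline*}
\int_{|z|\le M}\big(|T_\theta|^pm_\theta^{-\beta}\big)(\Psi_z(A))\,dz\\
\lesssim K^{\alpha+\eps}\sum_{\theta'}\int_{|z|\le2M}
\big(|T_{\theta'}|^pm_{\theta'}^{-\beta}\big)(\Psi_z(A))\,dz+\lambda^{-L}.
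\end{multline*}

Finally, integrate over $A\in U_{\sigma+1/(2K)}$. On this ball each $\Psi_z$
differs from the identity by $O(K^{-3})$ in the $C^1$ norm. Hence it is
injective, its Jacobian lies between $1/2$ and $2$, and its image contains
$U_\sigma$ and is contained in $U_{\sigma+1/K}$. A change of variables and a
division by $M^\ell$ complete the proof.
\end{proof}

\begin{lemma}\label{lm_iter}
Let $\kappa$ be a power of two with $\lambda^{-1/2-\eps}\le\kappa\le1$, and let
$\theta$ run over the dyadic subcubes of $\theta_0$ of side $\kappa$. Then
\[
J(\theta_0,1)\lesssim\lambda^{C\eps}\kappa^{-\alpha}\sum_\theta J(\theta,2)
+\lambda^{-L}.
\]
\end{lemma}

\begin{proof}
By the triangle inequality, a subdivision of a cube into $n$ subcubes costs at
most a factor $n^p$. This suffices if $\kappa\ge K^{-3}$. Otherwise, pass in
this way to the side $K^{-3}$, and then apply Lemma \ref{lm_step} as long as the
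current side is at least $\max\{K\kappa,K^3\lambda^{-1/2}\}$. There are
$O(1/\eps)$ steps, so $\sigma$ stays below $2$ and the total cost is
$O(\kappa^{-\alpha-\eps})$. When the process stops, the side lies between
$\kappa$ and $\lambda^{2\eps}\kappa$, and one concludes with the triangle
inequality.
\end{proof}

\begin{lemma}\label{lm_sup}
Let $I=[R/2,3R]$ and $R,N\ge1$. If $G(A,r)$ is continuously differentiable in
$r$ and
\[
\|G(\cdot,r)\|_{L^p(U_1)}+N^{-1}\|\partial_rG(\cdot,r)\|_{L^p(U_1)}\le\Lambda
\qquad\text{for every }r\in I,
\]
then $\big\|\sup_{r\in I}|G(\cdot,r)|\big\|_{L^p(U_1)}\lesssim(RN)^{1/p}\Lambda$.
\end{lemma}

\begin{proof}
Integrate in $A$ the inequality
\[
\sup_I|G|^p\le|I|^{-1}\int_I|G|^p\,dr+p\int_I|G|^{p-1}|\partial_rG|\,dr,
\]
and apply H\"older's inequality.
\end{proof}

\section{The case of a general convex body}

Here we prove Theorems \ref{thm_ae}, \ref{thm_moments} and \ref{thm_shell}.
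From now on $R$ is large and $I=[R/2,3R]$.

The exponents arise as follows. The part of the discrepancy that oscillates in
$r$ with frequency $N$ can be written as a sum over the points of the dual
lattice of size $N$, or as a sum over the points of the lattice of size $R$.
Both sums have the form $T_{\theta_0}$ with $\lambda\asymp RN$. We choose the
shorter one and decouple it into tubes of unit width. In both cases the
$L^{2d+2}$ norm turns out to be at most about $R^{(d-1)/2}N^{-1/(2d+2)}$, and
the power of $N$ cancels the one lost in Lemma \ref{lm_sup}.

\begin{lemma}\label{lm_low}
Let $p=2d+2$, $1\le N\le R^{1+\eps}$, $r\in I$ and $|c_n|\le1$. Then
\[
\int_{U_1}\Big|\sum_{n\in\Z^d,\ N\le|n|<2N}c_n\,e(rg(Bn))\Big|^p\,dB
\lesssim R^{C\eps}N^{p(d+1)/2-1}.
\]
\end{lemma}

\begin{proof}
Permutations and changes of sign of the coordinates of $n$ only replace $U_1$
with another ball. After splitting the sum into $O(1)$ parts, we may thus
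assume that $0\le n_i\le n_d$ for every $i$. After a further splitting into
$O(R^{C\eps})$ parts, we may assume that all the points $rn$ lie in $\Sigma$,
for some $\lambda\asymp RN$. We apply Lemma \ref{lm_iter} in case (I), with
$h=g$, $\nu=\sum c_n\delta_{rn}$, and $\kappa\asymp1/N$ such that $N\kappa$ is a
small constant.

Distinct points $rn$ and $rn'$ in the same $\Sigma_\theta$ have $n_d\ne n_d'$.
Hence $T_\theta$ has $O(N)$ terms. Moreover, if $n=n_d(t,1)$,
\[
g(Bn)-g(Bn')=(n_d-n_d')\,g(B(t,1))+O(N\kappa),
\]
so that $|g(Bn)-g(Bn')|\gtrsim1$ on $U_2$. Take polar coordinates $B=uB_0$, with
$|B_0|=1$ and $u\asymp1$. Then $T_\theta$ is a trigonometric sum in $u$ whose
frequencies are at distance $\gtrsim R$ from each other. It follows that
$\int_{U_2}|T_\theta|^2\lesssim N$, hence $J(\theta,2)\lesssim N^{p-1}$. There are
$O(N^{d-1})$ cubes, and
\[
(d^2-d)+(d-1)+(p-1)=(d+1)^2-1=p(d+1)/2-1.\qedhere
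\]
\end{proof}

Let $\psi$ be a Schwartz function on $\R$ with $\widehat\psi$ supported in
$\{1\le|\tau|\le4\}$. Let $Y$ be the set of $y\in\Z^d+x$ with
$R/C_0\le|y|\le C_0R$, where $C_0$ is so large that
$\rho(Ay)\notin[R/4,4R]$ for all other $y$ and all $A\in U_3$. Define
\begin{gather*}
F_N^\psi(A,r)=\sum_{y\in\Z^d+x}\psi\big(N(r-\rho(Ay))\big),\\
m_N(A,r)=1+\sum_{y\in Y}\frac1{1+(RN)^{-2\eps}N^2(r-\rho(Ay))^2},\\
Z_N=\max\{1,R/N\}^{(d-1)/2}.
\end{gather*}

\begin{lemma}\label{lm_high}
Let $r\in I$.

(1) If $R\le N\le R^{d+1}$ and $p=2d+2$, then
\[
\int_{U_1}|F_N^\psi(A,r)|^p\,dA\lesssim R^{p(d-1)/2+C\eps}N^{-1}.
\]

(2) If $R^{5/6}\le N\le R^{d+1}$, then
\[
\int_{U_1}|F_N^\psi(A,r)|^6\,m_N(A,r)^{-2}\,dA\lesssim Z_N^3R^{d-1+C\eps}N^{-1}.
\]
\end{lemma}

\begin{proof}
The points $y\notin Y$ contribute $O(R^{-L})$. As before, we may restrict the
sum to the points of $Y$ with $0\le y_i\le y_d$. Let $\Delta$ be a small
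constant multiple of $(RN)^{-\eps}$. Divide the range of $y_d$ into intervals
of length $\Delta R$. With a smooth partition of unity, divide $\widehat\psi$
into pieces supported in intervals of length $\Delta$. This produces
$O(R^{C\eps})$ sums, and we consider one of them. The new function, still
called $\psi$, satisfies
\begin{equation}\label{eq_psi}
|\psi(u)|\lesssim\Delta\,(1+\Delta^2u^2)^{-1}.
\end{equation}
After a complex conjugation, if necessary, $\widehat\psi(-\tau)$ is supported
within $\Delta$ of some $\tau_0\in[1,4]$, and
\[
\psi\big(N(r-\rho(Ay))\big)=\int_0^{+\infty}
\widehat\psi(-\tau)\,e(-\tau Nr)\,e\big(\rho(A\tau Ny)\big)\,d\tau .
\]
The points $\tau Ny$ lie in $\Sigma$ for some $\lambda\asymp RN$. Hence our sum
has the form $T_{\theta_0}$, with $h=\rho$ and a measure $\nu$ of total
variation $O(R^d)$. Let $\Xi$ be the set of the points $\tau_0Ny$ and let
$c=\tau_0Nr$. Then $m_{\theta_0}\lesssim m_N$, and $|T_\theta|\lesssim m_\theta$
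by \eqref{eq_psi}.

We apply Lemma \ref{lm_iter} with $\kappa\asymp\max\{R^{-1},(RN)^{-1/2}\}$. The
function $T_\theta$ is the sum of the terms $\psi(N(r-\rho(Ay)))$ with $y$ in a
cone of aperture $O(\kappa)$. By a comparison of volumes, $\rho(Ay)$ belongs to
a given interval of length one for $O((\kappa R)^{d-1})=O(Z_N)$ of these points.
Since $\Delta N\ge1$, \eqref{eq_psi} gives $|T_\theta|\lesssim Z_N$. On the other
hand, in polar coordinates $A=uA_1$ one finds, for $y\in Y$,
\[
\int_{U_2}\big|\psi\big(N(r-\rho(Ay))\big)\big|\,dA\lesssim(RN)^{-1}.
\]
Therefore $\sum_\theta\int_{U_2}|T_\theta|\lesssim R^{d-1}N^{-1}$.

In case (I), with $N\ge R$, one has $Z_N=1$ and
\[
\kappa^{-\alpha}\sum_\theta J(\theta,2)\lesssim R^{d^2-d}R^{d-1}N^{-1}
=R^{p(d-1)/2}N^{-1}.
\]
In case (II) one has $\alpha=0$ and
$|T_\theta|^6m_\theta^{-2}\lesssim|T_\theta|^4\lesssim Z_N^3|T_\theta|$.
\end{proof}

It remains to express the discrepancy through these sums. Set $\N=\V=0$ for
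$r<0$. All convolutions are in the variable $r$. Let $k$ be a real Schwartz
function with $\widehat k=1$ on $[-1,1]$ and $\widehat k=0$ outside $[-2,2]$.
Let $\varphi\ge0$ be smooth, with support in $[-1,1]$ and integral one. Put
\[
k_N(u)=Nk(Nu),\qquad \varphi_\delta(u)=\delta^{-1}\varphi(u/\delta),\qquad
\psi(u)=\int_{-\infty}^u(k_2-k_1).
\]
This $\psi$ and its derivative satisfy the hypotheses of Lemma \ref{lm_high}.

\begin{lemma}\label{lm_smooth}
Let $A\in U_1$ and $r\in I$.

(1) If $R^{-d}\le\delta\le1$, $N_1\delta\ge R^\eps$ and
$S=\D*k_{N_1}*\varphi_\delta$, then
\[
S(A,r-\delta)-O(1+R^{d-1}\delta)\le\D(A,r)\le S(A,r+\delta)+O(1+R^{d-1}\delta).
\]

(2) If $N\ge1$, then
\begin{align*}
\D*(k_{2N}-k_N)&=F_N^\psi+O(R^{-L}),\\
\partial_r\big(\D*(k_{2N}-k_N)\big)&=NF_N^{\psi'}+O(R^{-L}).
\end{align*}
\end{lemma}

\begin{proof}
(1) Since $\N$ increases with $r$, it lies between the values of
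$\N*\varphi_\delta$ at $r-\delta$ and at $r+\delta$. The corresponding values of
$\V*\varphi_\delta$ differ from $\V$ by $O(R^{d-1}\delta)$. Moreover
$|\D(A,u)|\lesssim(1+|u|)^d$, while
$\varphi_\delta-\varphi_\delta*k_{N_1}$ is $O(R^{-L}(1+|u|)^{-L})$, because
$N_1\delta\ge R^\eps$.

(2) One has $\N*(k_{2N}-k_N)=F_N^\psi$. All moments of $k_{2N}-k_N$ vanish and
$\V$ is a polynomial for $r>0$, so the contribution of $\V$ is $O(R^{-L})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_moments}]
Apply Lemma \ref{lm_smooth} with $\delta=R^{-d}$ and with
$N_1\in[R^{d+1},2R^{d+1})$ such that $N_1/R$ is a power of two. By Minkowski's
inequality, it suffices to estimate
\[
\D*k_{N_1}=\D*k_R+\sum_{N=R,2R,\dots,N_1/2}F_N^\psi+O(1)
\]
in $L^p(U_1)$, both for fixed $r$ and after taking the supremum over
$R-2\le r\le2R+2$. We shall reduce this to $O(\log R)$ functions $G_N$ with
\begin{equation}\label{eq_piece}
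\|G_N(\cdot,r)\|_{L^p(U_1)}+N^{-1}\|\partial_rG_N(\cdot,r)\|_{L^p(U_1)}
\lesssim R^{(d-1)/2+C\eps}N^{-1/p}
\end{equation}
for every $r\in I$. The first estimate of the theorem is then immediate, and the
second follows from Lemma \ref{lm_sup}. By Lemma \ref{lm_high} (1), the
functions $F_N^\psi$ satisfy \eqref{eq_piece}.

In the term $\D*k_R$ we multiply $k_R$ by a fixed smooth cutoff, equal to one on
$[-1,1]$ and supported in $[-2,2]$. This gives an error $O(1)$, and the new
kernel $\widetilde k$ has bounded $L^1$ norm. The function
\[
y\longmapsto\int_{\R}\widetilde k(u)\,\chi_{(r-u)\Omega}(Ay)\,du
\]
is smooth and supported in a ball of radius $O(R)$, and its derivatives of order
$j$ are $O(R^j)$. Hence its Fourier transform at $n$ is $O(R^d(R/|n|)^L)$. Let
$B$ be the inverse transpose of $A$. The Poisson summation formula and Lemma
\ref{lm_fourier} give
\[
\D*k_R=\sum_{N}G_N*\widetilde k+O(1),
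\]
where $N=1,2,4,\dots$ does not exceed $R^{1+\eps}$, and $G_N$ is the sum over
$0\le j<d$ of
\[
r^{(d-1)/2-j}|\det B|\sum_{N\le|n|<2N}e(n\cdot x)
\big(a_j(Bn)e(-rg(Bn))+b_j(Bn)e(rg(-Bn))\big).
\]
The map $A\mapsto B$ is a diffeomorphism, so we may integrate in $B$, over
finitely many balls. The amplitudes $N^{(d+1)/2}|\det B|\,a_j(Bn)$ have
derivatives in $B$ of each order bounded uniformly in $n$. Multiply them by a
cutoff and expand them in Fourier series on a cube of matrices. The coefficients
decay rapidly, uniformly in $n$, so Lemma \ref{lm_low} applies term by term,
after a complex conjugation. The terms with $b_j$ are handled by changing $n$
into $-n$. A derivative in $r$ only introduces factors $1/r$ or $g(\pm Bn)$, and
$g(\pm Bn)/N$ is an amplitude of the same kind. This proves \eqref{eq_piece}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ae}]
With $p=2d+2$ one has $(d-1)/2+1/p=d^2/p$. By Theorem \ref{thm_moments}, the set
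of $A\in\mathcal K$ such that
\[
\sup_{R\le r\le2R}|\D(A,r)|>R^{d^2/p+2\eps}
\]
has measure $O(R^{-p\eps})$. Apply the Borel--Cantelli lemma along the powers of
two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_shell}]
Say that $A$ has the property $\mathcal P(\mu)$ if the limit in the theorem is
uniform for $r^{-\mu}\le w\le1$. Fix $5/6<\mu^*<3d/4-1$, and let $\eps$ be small
in terms of $\mu^*$ and $d$. We have to show that almost every $A\in U_1$ has the
property $\mathcal P(\mu^*)$.

Since $|\partial_rm_N|\le Nm_N$, Lemma \ref{lm_high} (2) and Lemma \ref{lm_sup},
with $G=F_N^{\psi'}m_N^{-1/3}$ and $p=6$, give
\[
\int_{U_1}\sup_{r\in I}\big(|F_N^{\psi'}|^6m_N^{-2}\big)\,dA
\lesssim Z_N^3R^{d+C\eps}.
\]
By the Borel--Cantelli lemma, for almost every $A$, all large powers of two $R$,
and all $N=2^jR^{5/6}\le R^{d+1}$ with $j\ge0$,
\begin{equation}\label{eq_self}
|F_N^{\psi'}(A,r)|^6\le Z_N^3R^{d+C\eps}\,m_N(A,r)^2\qquad
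\text{for every }r\in I.
\end{equation}
Fix such an $A$ for which Theorem \ref{thm_ae} also holds. Implied constants may
now depend on $A$. For $d\ge3$,
\begin{equation}\label{eq_start}
\frac56+\frac{d^2}{2d+2}<d-1,
\end{equation}
so Theorem \ref{thm_ae} implies $\mathcal P(5/6)$. It is therefore enough to
prove that $\mathcal P(\mu)$ implies $\mathcal P(\mu+\eps)$ when
$5/6\le\mu\le\mu^*$.

Let $R\le r\le2R$ and $r^{-\mu-\eps}\le w\le1$. Put $N_0=R^{5/6}$ and
$\delta=R^{-\mu-2\eps}$, and choose $N_1\in[R^{\mu+3\eps},2R^{\mu+3\eps})$ such
that $N_1/N_0$ is a power of two. By Lemma \ref{lm_smooth} (1),
\[
|\D(A,r+w)-\D(A,r)|\lesssim w\sup_I|\partial_r(\D*k_{N_1})|+1+R^{d-1}\delta.
\]
The increment of $\V$ is of order $R^{d-1}w$, and the last two terms are
$o(R^{d-1}w)$. Hence it suffices to show that the supremum is $o(R^{d-1})$. By
Lemma \ref{lm_smooth} (2),
\[
\partial_r(\D*k_{N_1})=\D*k_{N_0}'
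+\sum_{N=N_0,2N_0,\dots,N_1/2}NF_N^{\psi'}+O(1).
\]
The first term is $O(N_0R^{d^2/(2d+2)+\eps})$, which is $o(R^{d-1})$ by
\eqref{eq_start}.

For the other terms, set $X=R^{d-1}/N$. By $\mathcal P(\mu)$, a shell of radius
comparable to $R$ and of width $(RN)^\eps/N$ contains
\[
O\big(R^{d-1}\max\{(RN)^\eps/N,R^{-\mu}\}\big)=O(R^{C\eps}X)
\]
lattice points. Summing over consecutive shells, one obtains
$m_N\lesssim R^{C\eps}X$. Then \eqref{eq_self} gives
\[
\big|NF_N^{\psi'}/R^{d-1}\big|^6\lesssim Z_N^3R^{d+C\eps}X^{-4}.
\]
If $N\le R$, then $Z_N^3\le R^{(d-1)/4}$ and $X\ge R^{d-2}$, so the right hand
side is at most $R^{(31-11d)/4+C\eps}\le R^{-1/2+C\eps}$. If $N\ge R$, then
$Z_N=1$ and the right hand side is $O(R^{4\mu^*+4-3d+C\eps})$. For small $\eps$
both exponents are negative. Since there are only $O(\log R)$ values of $N$, the
proof is complete.
\end{proof}

\section{The case of the ellipsoid}

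In this section $\Omega$ is the unit ball and $x=0$. Thus $\N(A,r)$ counts the
integer points in the ellipsoid $Q(y)\le r^2$, where $Q(y)=|Ay|^2$. The map
$A\mapsto A^TA$ is a submersion onto the positive definite matrices, so Theorems
\ref{thm_ae} and \ref{thm_shell} hold for almost every form $Q$.

\begin{proof}[Proof of Corollary \ref{cor_gaps}]
Apply Theorem \ref{thm_shell} with $r=s_j^{1/2}$ and $w=r^{1-3d/4+\eps}$. For
large $j$ the shell is not empty. Hence
\[
s_{j+1}-s_j\le(r+w)^2-r^2\le3r^{2-3d/4+\eps}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem_sharp}
For large $d$, the exponent $p=2d+2$ in Theorem \ref{thm_moments} is close to the
best possible. Let $d\ge4$. Consider the matrices $A$ with
$A^TA=\sigma\,\mathrm{Id}+W$, where $1\le\sigma\le2$ and $W$ is symmetric, with
trace zero and norm at most a small multiple of $R^{-2}$. They form a set of
measure $\asymp R^{-(d-1)(d+2)}$. Fix $W$, and let $R^2/\sigma$ run over an
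interval $[j+1/4,j+3/4]$ with $j$ an integer. Then $\N(A,R)$ is constant, while
$\V(A,R)$ grows at a rate $\asymp R^{d-2}$. It follows that
\[
\int_{\mathcal K}|\D(A,R)|^p\,dA\gtrsim R^{p(d-2)-(d-1)(d+2)}
\]
for a fixed compact set $\mathcal K$. Hence the first estimate in Theorem
\ref{thm_moments} is false when
\[
p>\frac{2(d-1)(d+2)}{d-3}=2d+8+\frac{20}{d-3}.
\]
In particular, G\"otze's conjecture cannot be reached by letting $p\to+\infty$ in
that estimate.
\end{remark}

\end{document}
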